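# Sets avoiding unit distance in high dimensions: beyond the bound $2^{-n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m_1(\mathbb R^n)$ be the supremum of the upper densities of measurable subsets of $\mathbb R^n$ with no two points at distance one. We prove that $m_1(\mathbb R^n)\le 2.447^{-n}$ for large $n$. This proves the conjecture $m_1(\mathbb R^n)<2^{-n}$ of Erdős, Moser, Larman and Rogers in all sufficiently large dimensions. It also raises the lower bound for the chromatic number of $\mathbb R^n$ from $(2+o(1))^n$ to $2.447^n$. More generally, we bound $m_1$ in terms of spherical codes. If the classical lower bound for kissing numbers has the correct exponent, our bound matches the known upper bound $(3\sqrt3/2+o(1))^n$ for the chromatic number.

## 1. Introduction

Let $\chi(\mathbb R^n)$ be the least number of colours needed to colour $\mathbb R^n$ so that points at distance one get different colours. Let $\chi_{\rm m}(\mathbb R^n)$ be the same quantity for measurable colour classes. Then $\chi_{\rm m}(\mathbb R^n)\ge 1/m_1(\mathbb R^n)$.

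A conjecture attributed to Erdős and to Moser, Larman and Rogers (see [2, 13]) states that
$$m_1(\mathbb R^n)<2^{-n}\qquad(n\ge2).$$
Erdős also asked for the value of $\lim\chi(\mathbb R^n)^{1/n}$, if it exists (see [5]).

### Previous results

Ambrus, Csiszárik, Matolcsi, Varga and Zsámboki [1] proved the conjecture for $n=2$. Keleti, Matolcsi, de Oliveira Filho and Ruzsa [10] proved it for sets with *block structure*. These are unions of blocks such that distances are less than one within a block and greater than one between blocks.

For general sets, Frankl and Wilson [7] proved the first bound of the form $m_1(\mathbb R^n)\le(a+o(1))^{-n}$ with $a>1$. Raigorodskii [14] obtained $a=1.239$, and Bachoc, Passuello and Thiery [3] obtained $a=1.268$. The double-cap theorem of Ibiapina, Gomes, Pio, Belo and Ferreira [8] implies $a=\sqrt2$.

The best previous bounds are those of Davies [5]:
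$$(2+o(1))^n\le \frac1{m_1(\mathbb R^n)}\le\chi(\mathbb R^n)\le\Big(\frac{3\sqrt3}2+o(1)\Big)^n,\qquad \frac{3\sqrt3}{2}=2.598\ldots\tag{1}$$
The lower bound $(2+o(1))^n$ for the chromatic number is also reported in [12]. For the upper bound see also [6], which credits this base to Hoffman. Davies conjectured that one of the two bases in (1) is tight. He also proved [5, Theorem 1.1] that
$$\chi(\mathbb Q^n)=\chi(\mathbb R^n)=\chi_{\rm m}(\mathbb R^n)\qquad(n\ge5).\tag{2}$$
Because of its error term, (1) does not give $m_1(\mathbb R^n)<2^{-n}$ in any dimension.

### New results

Let $S(n,\theta)$ be the largest number of unit vectors in $\mathbb R^n$ with pairwise angles at least $\theta$. Thus $S(n,\pi/2)=2n$, and $S(n,\pi/3)$ is the kissing number.

**Theorem A.** For every fixed $\theta\in[\pi/3,\pi/2]$,
$$m_1(\mathbb R^n)\le e^{o(n)}\,S(n,\theta)\Big(1+\frac1{\sin(\theta/2)}\Big)^{-n}.$$

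The choice $\theta=\pi/2$ already gives $m_1(\mathbb R^n)\le(1+\sqrt2+o(1))^{-n}$.

**Corollary B.** For all sufficiently large $n$,
$$m_1(\mathbb R^n)\le2.447^{-n}<2^{-n}\qquad\text{and}\qquad\chi(\mathbb R^n)=\chi(\mathbb Q^n)\ge2.447^n .$$

*Proof.* Kabatiansky and Levenshtein [9] proved that, for $0<\theta<\pi/2$,
$$\tfrac1n\log S(n,\theta)\le(1+r)\log(1+r)-r\log r+o(1),\qquad r=\frac{1-\sin\theta}{2\sin\theta}.$$
At $\theta=83^\circ$ the main term is less than $0.02474$, and $1+1/\sin(\theta/2)>2.5091$. Since $2.5091\,e^{-0.02474}>2.4477$, the result follows from Theorem A and (2). ∎

**Corollary C.** We have $\chi(\mathbb R^n)\ge 1/m_1(\mathbb R^n)\ge3^{\,n-o(n)}/S(n,\pi/3)$. Consequently, if the Chabauty–Shannon–Wyner bound $S(n,\pi/3)\ge(2/\sqrt3+o(1))^n$ is tight, then
$$\lim\chi(\mathbb R^n)^{1/n}=\lim m_1(\mathbb R^n)^{-1/n}=3\sqrt3/2 .$$

This follows from Theorem A at $\theta=\pi/3$, together with (1) and (2).

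So the base $2$ in (1) is not tight, and any improvement of the base $3\sqrt3/2$ would give exponentially better kissing configurations. We do not determine the base unconditionally. Our argument is asymptotic and does not settle the conjecture in small dimensions.

### Method

For motivation, suppose that the set has block structure. Each block has at most the volume of a ball of radius $1/2$. By the Brunn–Minkowski inequality, its $R$-neighbourhood is larger by a factor of at least $(1+2R)^n$, as in [10]. For $2R=1/\sin(\theta/2)$, the overlap of these neighbourhoods is controlled by spherical codes of angle $\theta$.

A general set has no blocks, so we need a substitute for the convex hull of a block. To a measure $P$ on the set we attach a convex body. It records how far the barycentre of $P$ can be moved while essentially preserving which points lie within distance one. Proposition 5 is an asymptotic Santaló-type inequality for this body.

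Its proof adapts the key idea of [8]. One deforms an object and its dual by paired projective maps, and reads the second-order condition at a maximum as an inequality between moment matrices. Here the paired maps are a translation of the body and the dual projective map of its polar. We use this mechanism, but no theorem of [8].

The use of Laplace transforms and covariance matrices in such perturbations goes back to Klartag [11]. Lemma 1 uses the fact that a compact set avoiding distance one also avoids all nearby distances, which is exploited in [5, §8] as well.

## 2. Conventions

We normalize Lebesgue measure, written $\operatorname{vol}$, so that the closed ball $B(x,r)$ has volume $r^n$. Densities of measures on $\mathbb R^n$ are taken with respect to $\operatorname{vol}$. For a probability measure $P$, we write $\bar P$ for its barycentre and $P_H$ for $P$ conditioned on $H$.

Fix a small $\eta\in(0,1/100)$ and put
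$$\kappa=\eta/2,\qquad L=7/\eta^2 .$$
Throughout, $A\subset\mathbb R^n$ is a compact set with no two points at distance one, and $n$ is large in terms of the fixed parameters. Terms $o(1)$ may depend on these parameters, but are uniform in $A$ and in all measures considered. The constants in $O(\eta)$ are absolute.

Let $\mathcal P$ be the set of probability measures on $A$ that have density at most $L^n$ and are supported in some ball of radius one. Define
$$K(P,Q)=(P\otimes Q)\{|x-y|<1\},\qquad d(P,P')=\sup_{Q\in\mathcal P}|K(P,Q)-K(P',Q)|.$$
The form $K$ is symmetric and bilinear, and $d$ is a jointly convex pseudometric.

For a compactly supported probability measure $P$ with bounded density $f$, put
$$\Phi(P)=\sup\big\{\varphi:\ \text{for some }z\in\mathbb R^n,\ \ f(x)\le e^{-n\varphi-\kappa n|x-z|^2}\text{ a.e.}\big\}.$$
The following facts are immediate.

- We have $f\le e^{-n\Phi(P)}$ and $\Phi(P_H)\ge\Phi(P)+\frac1n\log P(H)$.
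- If $P$ is supported in a unit ball and $f\le b^{-n}$, then $\log b-\kappa\le\Phi(P)\le0$.

Gaussians maximize entropy at fixed covariance. By Stirling's formula, this says that a compactly supported probability density $f$ with covariance matrix $\Sigma$ satisfies
$$\frac1{2n}\log\det(n\Sigma)\ge-\frac1n\int f\log f\,d\!\operatorname{vol}-o(1).\tag{3}$$

## 3. A zero–one law

**Lemma 1.** There is $c=c(\eta)\in(0,1)$ such that any probability measures $P,Q$ on $A$ with densities at most $(2L)^n$ satisfy
$$(P\otimes Q)\big\{\,\big||x-y|^2-1\big|\le c\,\big\}\le e^{-n}.$$

*Proof.* Let $f,g$ be the densities of $P,Q$ with respect to ordinary Lebesgue measure. The unit ball contains a cube of side $2/\sqrt n$, so $f,g\le(L^2n)^{n/2}$. Hence $\|f\|_2\|g\|_2\le(L^2n)^{n/2}$.

The characteristic function of $|x-y|^2$ is
$$\psi(\xi)=\iint f(x)e^{i\xi|x|^2}\,g(y)e^{i\xi|y|^2}\,e^{-2i\xi x\cdot y}\,dx\,dy .$$
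By Cauchy–Schwarz and Plancherel,
$$|\psi(\xi)|\le(\pi/|\xi|)^{n/2}\|f\|_2\|g\|_2\le(T/|\xi|)^{n/2},\qquad T=4L^2n.$$

Let $k=\lceil n/4\rceil$. By Fourier inversion, $|x-y|^2$ has a $C^k$ density $p$ on $\mathbb R$, with
$$\|p^{(k)}\|_\infty\le\int|\xi|^k\min\{1,(T/|\xi|)^{n/2}\}\,d\xi\le T^{k+1}.$$
Since $A$ is compact, $p$ vanishes in a neighbourhood of $1$. Put $c=(16e^6L^2)^{-1}$. For $|t|\le c$, Taylor's theorem gives
$$p(1+t)\le T^{k+1}c^k/k!\le T(eTc/k)^k\le Te^{-5n/4}.$$
Integrating over $|t|\le c$ proves the lemma. ∎

Call a probability measure $P$ on $A$ **regular**, with *centre* $m$ and *size* $V\in\frac1n\mathbb Z_{\ge0}$, if
$$V\le|x-m|^2\le\min\{V+\tfrac1n,\,4\}\quad\text{on }\operatorname{supp}P,$$
and
$$\int e^{na\cdot(x-m)}\,dP(x)\le n^3e^{n|a|^2/(4\kappa)}\quad\text{for all }a\in\mathbb R^n .$$
For every unit vector $e$ and every $t>0$, Chernoff's bound then gives
$$P\{|e\cdot(x-m)|>t\}\le2n^3\exp(-\kappa nt^2).\tag{4}$$
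In particular, $|\bar P-m|=o(1)$.

**Lemma 2.** Let $P$ be a probability measure on $A$ with bounded density, supported in a unit ball. There is a finite convex combination $\tilde P=\sum w_iP_i$ of regular measures, with all $w_i>0$, such that
$$(1-2/n)\tilde P\le P\qquad\text{and}\qquad\Phi(P_i)\ge\Phi(P)-\tfrac{5\log n}n .$$

*Proof.* Let $f_0$ be the density of $P$. Put $\varphi=\Phi(P)-1/n$, and choose $z$ with $f_0\le e^{-n\varphi-\kappa n|x-z|^2}$.

Suppose that $0\le f_j\le f_0$ has mass greater than $1/n$. Put
$$g=f_je^{\kappa n|x-z|^2}\le e^{-n\varphi},\qquad J(m)=\int g(x)e^{-\kappa n|x-m|^2}\,d\!\operatorname{vol}(x).$$
Choose $m$ maximizing $J$. Then $J(m)\ge J(z)>1/n$, so the probability density $r=g\,e^{-\kappa n|x-m|^2}/J(m)$ satisfies
$$r\le ne^{-n\varphi-\kappa n|x-m|^2}.$$
Since $\nabla J(m)=0$, the point $m$ is the barycentre of $r$. Thus $|x-m|\le2$ on the support of $r$. The inequality $J(m+a/(2\kappa))\le J(m)$ says exactly that
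$$\int e^{na\cdot(x-m)}r\,d\!\operatorname{vol}\le e^{n|a|^2/(4\kappa)}.$$

Let $s^{-1}=n\max_{x\in\operatorname{supp}P}e^{\kappa n|x-z|^2}$. Then $sr\le f_j$, and we set $f_{j+1}=f_j-sr$. As $s$ does not depend on $j$, after finitely many steps the remaining mass is at most $1/n$. Discard it.

Split each $r$ among the at most $5n$ shells $V\le|x-m|^2<V+1/n$. Discard the shells of $r$-mass less than $n^{-3}$. On each remaining shell, the conditioned measure is regular and has density at most $n^4e^{-n\varphi-\kappa n|x-m|^2}$. The total discarded mass is at most $1/n+5/n^2\le2/n$. Normalize what remains. ∎

For regular $P,Q$ with centres $m,m'$ and sizes $V,V'$, put
$$D(P,Q)=|m-m'|^2+V+V'.$$

**Lemma 3.** There is $\gamma=\gamma(\eta)>0$ such that all regular $P,Q$ with densities at most $(2L)^n$ satisfy
$$|D(P,Q)-1|>c/2\qquad\text{and}\qquad\big|K(P,Q)-\mathbf 1_{\{D(P,Q)<1\}}\big|\le e^{-\gamma n}.$$

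*Proof.* This is clear if $|m-m'|>6$. Otherwise, on the two supports,
$$|x-y|^2=D(P,Q)+2(x-m)\cdot(m-y)-2(y-m')\cdot(m-m')+O(1/n),$$
and $|m-y|\le8$. Apply (4) to $x$ with $y$ fixed, and then to $y$. For a suitable $\gamma$, the quantity $|x-y|^2$ is within $c/2$ of $D(P,Q)$ with probability at least $1-e^{-\gamma n}$. Lemma 1 therefore excludes $|D(P,Q)-1|\le c/2$, and both claims follow. ∎

**Lemma 4.** If $P\in\mathcal P$ is regular and $P(H)\ge e^{-\gamma n/2}$, then $d(P,P_H)\le3/n$.

*Proof.* Given $Q\in\mathcal P$, apply Lemma 2 to it. The pieces $Q_i$ have densities at most $n^5(Le^\kappa)^n\le(2L)^n$. By Lemma 3, one of the events $\{|x-y|<1\}$ and $\{|x-y|\ge1\}$ has $P\otimes Q_i$-measure at most $e^{-\gamma n}$. The same event has $P_H\otimes Q_i$-measure at most $e^{-\gamma n/2}$. Hence
$$|K(P,Q)-K(P_H,Q)|\le e^{-\gamma n/2}+2/n\le3/n.\qquad∎$$

## 4. A Santaló-type inequality

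For $P\in\mathcal P$ and $t\ge0$, define
$$\mathcal E_t(P)=\{P'\in\mathcal P:\ P'\ll P,\ d(P,P')\le t\},$$
$$C_t(P)=\operatorname{cl}\{\bar P'-\bar P:\ P'\in\mathcal E_t(P)\}+B(0,\eta).$$
The set $\mathcal E_t(P)$ is convex and contains $P$. So $C_t(P)$ is a convex body containing $B(0,\eta)$.

For such a body $C$, let $h_C(u)=\max_{x\in C}x\cdot u$ be its support function and $C^\circ=\{h_C\le1\}$ its polar. Put
$$Z_t(P)=\tfrac1n\log\operatorname{vol}\big(C_t(P)^\circ\big),\qquad F_t(P)=\Phi(P)+Z_t(P).$$
For $t=n^{-1/2}$, we write $\mathcal E(P)$ for $\mathcal E_t(P)$ and $h_P$ for the support function of $C_t(P)$.

**Proposition 5.** For large $n$, every $P\in\mathcal P$ satisfies $F_{n^{-1/2}}(P)\le\eta/2$. Consequently, if $P$ has density at most $b^{-n}$, then
$$\operatorname{vol}\{u:h_P(u)\le s\}\le(e^\eta s/b)^n\qquad(s\ge0).\tag{5}$$

*Proof.* The first statement implies (5), by homogeneity and the bound $\Phi(P)\ge\log b-\eta/2$.

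We always have $Z_t\le\log(1/\eta)$ and $\Phi\le0$. Therefore $F_t\le\log(1/\eta)$. Moreover, $F_t(P)\ge0$ implies $\Phi(P)\ge\log\eta$.

We prove the following claim for some $\delta=\delta(\eta)>0$.

> If $P\in\mathcal P$, $t\ge5/n$ and $F_t(P)\ge\eta/2$, then some $P'\in\mathcal P$ satisfies $F_{t-5/n}(P')\ge F_t(P)+\delta$.

If the proposition failed, we could start at $t=n^{-1/2}$ and apply the claim a bounded number of times to contradict $F_t\le\log(1/\eta)$.

**Step 1: reduction to a regular measure.** Apply Lemma 2 to $P$. The pieces $P_i$ have densities at most $n^5\eta^{-n}$, so they belong to $\mathcal P$. We have $d(P,\tilde P)\le2/n$, and the barycentres of $P$ and $\tilde P$ differ by at most $4/n$.

If $P_i'\in\mathcal E_{t-2/n}(P_i)$ for each $i$, then $\sum w_iP_i'\in\mathcal E_t(P)$. Hence the support functions $h$ of $C_t(P)$ and $h_i$ of $C_{t-2/n}(P_i)$ satisfy
$$h(u)\ge\sum w_ih_i(u)-\frac{4|u|}n\ge\Big(1-\frac4{\eta n}\Big)\sum w_ih_i(u).$$
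Since $\int e^{-h_C}\,d\!\operatorname{vol}=n!\operatorname{vol}(C^\circ)$, Hölder's inequality gives
$$Z_t(P)\le\sum w_iZ_{t-2/n}(P_i)+o(1).$$
So $F_{t-2/n}(P_i)\ge F_t(P)-o(1)$ for some $i$.

Replace $(P,t)$ by $(P_i,t-2/n)$. Now $P$ is regular, $t\ge3/n$ and $F_t(P)\ge\eta/3$. It suffices to find $P'\in\mathcal P$ with $F_{t-3/n}(P')\ge F_t(P)+2\delta-o(1)$. Translate so that $\bar P=0$; then $|x|\le2$ on $\operatorname{supp}P$. Write $C=C_t(P)$.

**Step 2: the paired deformation.** Suppose that $P(H)\ge e^{-\gamma n/2}$ and $P_H\in\mathcal P$. Let $p$ be the barycentre of $P_H$. Lemma 4 and the triangle inequality give
$$C_{t-3/n}(P_H)\subset C-p .$$
In particular, $p$ is an interior point of $C$.

The projective map $u\mapsto u/(1-p\cdot u)$ sends $C^\circ$ onto $(C-p)^\circ$. Its Jacobian is
$$(1-p\cdot u)^{-n-1}\ge e^{(n+1)p\cdot u}.$$
Let $\nu$ be the uniform probability measure on $U=(1+\frac1n)C^\circ\subset B(0,2/\eta)$, and put
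$$\Psi(q)=\frac1n\log\int e^{nq\cdot(u-\bar\nu)}\,d\nu(u).$$
Integrating the Jacobian bound over $C^\circ$ gives
$$F_{t-3/n}(P_H)\ge F_t(P)+\tfrac1n\log P(H)+p\cdot\bar\nu+\Psi(p).\tag{6}$$

Let $I(a)=\sup_q\,(a\cdot q-\Psi(q))$ be the Legendre transform of $\Psi$. We recall its standard properties (see [4]). It is nonnegative and lower semicontinuous, with $I(0)=0$. It is smooth on the interior of $U-\bar\nu$ and infinite elsewhere. For $a$ in this interior, there is a unique $q$ such that the probability measure $\nu_a\propto e^{nq\cdot u}\nu$ has barycentre $\bar\nu+a$. If $\Gamma_a$ is the covariance matrix of $\nu_a$, then $\nabla^2I(a)=(n\Gamma_a)^{-1}$.

The entropy of $\nu_a$ is $\log\operatorname{vol}(U)-nI(a)$. So (3) gives
$$\tfrac1{2n}\log\det(n\Gamma_a)\ge Z_t(P)-I(a)-o(1).\tag{7}$$

To control the term $p\cdot\bar\nu$ in (6), we choose $H$ inside the half-space
$$H_0=\{x:x\cdot\bar\nu\ge-1/n\}.$$
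Under $P$, the variable $x\cdot\bar\nu$ has mean zero and is at most $4/\eta$. Hence $P(H_0)\ge\eta/(5n)$. Put
$$\Lambda(a)=\frac1n\log\int_{H_0}e^{na\cdot x}\,dP(x).$$
Then $\Lambda(0)=o(1)$ and $|\Lambda(a)-\Lambda(0)|\le2|a|$. Also $\nabla^2\Lambda(a)=n\Sigma_a$, where $\Sigma_a$ is the covariance matrix of the probability measure $\mathbf 1_{H_0}e^{na\cdot x-n\Lambda(a)}P$. This measure has density at most $\exp(-n(\Phi(P)-4|a|-o(1)))$. So (3) gives
$$\tfrac1{2n}\log\det(n\Sigma_a)\ge\Phi(P)-4|a|-o(1).\tag{8}$$

**Step 3: the second variation.** Set $\beta=\eta^3/16$ and $\varepsilon=\min\{\eta/100,\gamma/10\}$. Let $a$ maximize the upper semicontinuous function
$$G(a)=\Lambda(a)-I(a)-\tfrac\beta2|a|^2$$
on $B(0,\varepsilon)$. From $G(a)\ge G(0)$ we get $I(a)\le2\varepsilon$. In particular, $G$ is smooth near $a$.

Suppose that $|a|<\varepsilon$. Then $\nabla^2G(a)\preceq0$, that is,
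$$n\Sigma_a\preceq(n\Gamma_a)^{-1}+\beta\,\mathrm{Id}.$$
Since $\operatorname{tr}\Gamma_a\le4/\eta^2$, taking determinants gives
$$\det(n\Sigma_a)\det(n\Gamma_a)\le\det(\mathrm{Id}+\beta n\Gamma_a)\le e^{\beta n\operatorname{tr}\Gamma_a}\le e^{\eta n/4}.$$
But (7) and (8) give
$$\det(n\Sigma_a)\det(n\Gamma_a)\ge e^{2n(F_t(P)-6\varepsilon-o(1))}\ge e^{\eta n/2}.$$
This is a contradiction. Hence $|a|=\varepsilon$, and $G(a)\ge G(0)$ yields
$$\Lambda(a)-I(a)\ge\beta\varepsilon^2/2-o(1).\tag{9}$$

**Step 4: the choice of $H$.** Cut $H_0$ into the slices $j/n\le a\cdot x<(j+1)/n$ with $j\in\mathbb Z$. At most $n$ of them meet $\operatorname{supp}P$. Let $H$ be the slice that contributes most to the integral defining $\Lambda(a)$, and let $p$ be the barycentre of $P_H$. Then
$$\tfrac1n\log P(H)+a\cdot p\ge\Lambda(a)-o(1).$$
In particular, $P(H)\ge e^{-5\varepsilon n}\ge e^{-\gamma n/2}$. The density of $P_H$ is at most $e^{5\varepsilon n}\eta^{-n}\le L^n$. So Step 2 applies.

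We have $p\cdot\bar\nu\ge-1/n$ and $\Psi(p)\ge a\cdot p-I(a)$. Thus (6) and (9) give
$$F_{t-3/n}(P_H)\ge F_t(P)+\Lambda(a)-I(a)-o(1)\ge F_t(P)+\beta\varepsilon^2/2-o(1).$$
This proves the claim with $\delta=\beta\varepsilon^2/4$. ∎

## 5. Two geometric lemmas

Let $P$ be regular, with centre $m$ and size $V$. For a probability measure $P'\ll P$ and a point $y$ with $|y-m|\le3$, expanding the square gives
$$\int|x-y|^2\,dP'(x)=V+|y-m|^2+2(m-y)\cdot(\bar P'-\bar P)+o(1).\tag{10}$$
Define
$$N(P)=\big\{y\in A:\ P\{x:|x-y|<1\}\ge1-1/n\big\}\subset B(m,3).$$
Lemma 3 and Markov's inequality show that, for regular $P,Q\in\mathcal P$,
$$D(P,Q)<1\quad\Longrightarrow\quad Q(N(P))\ge1/2.\tag{11}$$

The next lemma replaces the isodiametric inequality for blocks.

**Lemma 6.** Let $P\in\mathcal P$ be regular, with centre $m$ and size $V<1/2$. Suppose its density is at most $b^{-n}$, where $1/5\le b\le1$. Put $\tau=1/2-V$. Then
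$$\tau\ge b^2-O(\eta)\qquad\text{and}\qquad\operatorname{vol}\big(N(P)\setminus B(m,1/\sqrt2)\big)\le\Big(\frac\tau{2b}+O(\eta)\Big)^n.$$

*Proof.* Partition $N(P)$ into at most $(7/\eta)^n$ Borel cells, each contained in a ball of radius $\eta$. The cells of volume less than $L^{-n}$ have total volume at most $\eta^n$.

Let $y$ belong to any other cell, and let $Q\in\mathcal P$ be the uniform measure on that cell. For every $P'\in\mathcal E(P)$,
$$K(P',Q)\ge K(P,Q)-n^{-1/2}\ge1-o(1).$$
Hence $P'(B(y,1+2\eta))\ge1-o(1)$. Since $|x-y|\le5$ on the support of $P'$, we get $\int|x-y|^2\,dP'\le(1+2\eta)^2+o(1)$. Taking the supremum over $P'$ in (10) gives
$$2h_P(m-y)\le1-V-|y-m|^2+11\eta .$$
By (5), for every $s\in[0,1/2]$,
$$\operatorname{vol}\{y\in N(P):|y-m|^2\ge s\}\le\eta^n+\Big(\frac{e^\eta(1-V-s+11\eta)}{2b}\Big)^n\le\Big(\frac{1-V-s}{2b}+O(\eta)\Big)^n .$$

The choice $s=1/2$ gives the second claim. For $s=V$, the set on the left has $P$-measure at least $1/2$, by (11) with $Q=P$. Its volume is therefore at least $b^n/2$. Hence $b\le\tau/b+O(\eta)$, which is the first claim. ∎

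**Lemma 7.** For all $c,q\in(0,1)$ there is $q'>0$, independent of $n$, with the following property. If a probability measure $M$ on a ball of radius $5$ satisfies
$$(M\otimes M)\{|x-x'|^2\le1-c\}\ge q,$$
then some ball of radius $1/\sqrt2$ has $M$-measure at least $q'$.

*Proof.* Centre the given ball at the origin, and let $k=\lceil2\cdot10^4/(qc^2)\rceil$. The matrix $\int xx^T\,dM$ has trace at most $25$. Let $E$ be the span of its top $k$ eigenvectors, or $E=\mathbb R^n$ if $n\le k$. Write $x_\perp$ for the component of $x$ orthogonal to $E$.

The mean of $(x_\perp\cdot x'_\perp)^2$ is the sum of the squares of the remaining eigenvalues, which is at most $625/k$. So $x_\perp\cdot x'_\perp>c/4$ has probability at most $q/2$. Consequently $|x_\perp|^2+|x'_\perp|^2\le1-c/2$ with probability at least $q/2$. This implies
$$M\{|x_\perp|^2\le1/2-c/4\}\ge q/4 .$$

Cover $E\cap B(0,5)$ by at most $(1+20/\sqrt c)^k$ balls of radius $\sqrt c/2$ centred in $E$. The concentric balls of radius $1/\sqrt2$ cover $B(0,5)\cap\{|x_\perp|^2\le1/2-c/4\}$. One of them has the required mass. ∎

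## 6. Proof of Theorem A

Fix $\lambda$ with $1\le\lambda<1/\sin(\theta/2)$; note that $\lambda<2$. Take $\eta$ small in terms of $\lambda$ and $\theta$. We show that, for large $n$,
$$m_1(\mathbb R^n)\le e^{O(\eta)n}\max\big\{2.7^{-n},\ S(n,\theta)(1+\lambda)^{-n}\big\}.\tag{12}$$

This suffices. Indeed, the caps of angular radius $\theta$ about a maximal code cover the sphere, so $S(n,\theta)\ge(\sin\theta)^{1-n}$. Also
$$(1+\lambda)\sin\theta\le2\cos\tfrac\theta2\,\big(1+\sin\tfrac\theta2\big)\le3\sqrt3/2<2.7 .$$
So the second term in (12) is the larger one for large $n$. Letting $\eta\to0$ and then $\lambda\to1/\sin(\theta/2)$ gives the theorem.

To prove (12), it is enough to bound $\alpha^n$ whenever $\alpha\ge1/3$ and $\alpha^n<m_1(\mathbb R^n)$. Intersect an avoiding set of upper density greater than $\alpha^n$ with a suitable large cube, and use inner regularity. This gives a compact set $A$ with no unit distance and a cube $\Omega\supset A+B(0,5)$ such that
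$$\operatorname{vol}(A)\ge\alpha^n\operatorname{vol}(\Omega).$$

### Step 1: a family of comparable regular measures

Put $A_0=A$. As long as $\operatorname{vol}(A_j)\ge\operatorname{vol}(A)/2$, let $E_j$ be an intersection of $A_j$ with a ball of radius $1/\sqrt2$ having the largest possible volume $v_j$. Put $A_{j+1}=A_j\setminus E_j$.

The sequence $v_j$ is nonincreasing. Averaging over centres in $\Omega$ gives
$$\tfrac12(3\sqrt2)^{-n}\le v_j\le2^{-n/2}.$$
So the process stops, and the $v_j$ lie in at most $2n$ dyadic ranges. Hence there are a number $v$, equal to one of the $v_j$, and a block of consecutive indices with $v\le v_j\le2v$, such that the union $A'$ of the corresponding $E_j$ has volume at least $\operatorname{vol}(A)/(4n)$. The greedy choice at the first index of the block shows that
$$\operatorname{vol}\big(A'\cap B(z,1/\sqrt2)\big)\le2v\qquad\text{for all }z\in\mathbb R^n.\tag{13}$$

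Put $b=e^{-\eta}v^{1/n}$, so that $1/5\le b\le1$. Apply Lemma 2 to the uniform probability measure on each $E_j$ in the block. The resulting regular measures have densities at most $n^5e^{\kappa n}/v\le b^{-n}$, and they belong to $\mathcal P$.

Each of them is supported in a ball of radius $1/\sqrt2$, so its size is at most $1/2+o(1)$. By Lemma 3 with $Q=P$, its size is less than $1/2$. There are at most $n$ possible sizes. Keep the size that carries the most volume.

We obtain regular measures $P_i\in\mathcal P$ with densities at most $b^{-n}$, centres $m_i$ and a common size $V<1/2$. We also obtain weights $w_i>0$ with
$$\sum_iw_iP_i\le\operatorname{vol}|_{A'},\qquad\sum_iw_i\ge\frac{\alpha^n\operatorname{vol}(\Omega)}{5n^2}.\tag{14}$$
Put $\tau=1/2-V$. By Lemma 6, $\tau\ge b^2-O(\eta)$.

### Step 2: moving many measures towards one point

Let $\rho\in[2b,3b]$; its value is chosen below. Put
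$$Y_i=\big\{y:\ \rho-\tfrac1n\le|y-m_i|\le\rho,\ \ h_{P_i}(y-m_i)>e^{-2\eta}\rho b\big\}\subset\Omega .$$
The annulus has volume at least $\rho^n/4$. By (5), the second condition removes volume at most $e^{-\eta n}\rho^n$. So $\operatorname{vol}(Y_i)\ge\rho^n/5$.

Averaging over $\Omega$ and using (14), we find a point $y$ such that $\mathcal I=\{i:y\in Y_i\}$ satisfies
$$W:=\sum_{i\in\mathcal I}w_i\ge\frac{(\alpha\rho)^n}{25n^2}.\tag{15}$$

For $i\in\mathcal I$, the supremum of $(y-m_i)\cdot(\bar P'-\bar P_i)$ over $P'\in\mathcal E(P_i)$ exceeds $\rho(b-3\eta)>0$. The set $\mathcal E(P_i)$ is convex and contains $P_i$. So we may choose $P_i'\in\mathcal E(P_i)$ with
$$(y-m_i)\cdot(\bar P_i'-\bar P_i)=\rho(b-3\eta).$$
Put $u_i=\bar P_i'-y$. Then $u_i\cdot(m_i-y)=\rho(\rho-b+3\eta)+o(1)$. Cauchy–Schwarz and (10) now give
$$|u_i|\ge\rho-b,\qquad\int|x-y|^2\,dP_i'(x)=\tfrac12-\tau+\rho^2-2\rho b+O(\eta).\tag{16}$$
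By the definition of $d$, used once in each argument of $K$,
$$|K(P_i',P_j')-K(P_i,P_j)|\le2n^{-1/2}\qquad(i,j\in\mathcal I).\tag{17}$$

### Step 3: the case $\tau\ge2b^2$

Take $\rho=2.7\,b$. By (16), for small $\eta$,
$$\int|x-y|^2\,dP_i'\le\tfrac12-0.11\,b^2+O(\eta)\le0.496 .$$
Define the probability measures
$$M=\frac1W\sum_{i\in\mathcal I}w_iP_i,\qquad M'=\frac1W\sum_{i\in\mathcal I}w_iP_i'.$$
Two independent samples from $M'$ have mean squared distance at most $0.992$. By Markov's inequality, $K(M',M')\ge0.008$. By (17) and bilinearity, $K(M,M)\ge0.007$. The density of $M$ is at most $b^{-n}$, so Lemma 1 gives
$$(M\otimes M)\{|x-x'|^2\le1-c\}\ge0.006 .$$

The measure $M$ is supported in $B(y,5)$. By Lemma 7, some ball of radius $1/\sqrt2$ has $M$-measure at least $q'=q'(\eta)>0$. From (13) and (14) we get
$$q'W\le2v=2e^{\eta n}b^n.$$
Together with (15), this gives $\alpha^n\le e^{O(\eta)n}\,2.7^{-n}$.

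### Step 4: the case $\tau<2b^2$

Take $\rho=(1+\lambda)b$. For $i,j\in\mathcal I$, write $i\sim j$ if $D(P_i,P_j)<1$. This relation is symmetric and reflexive.

*Each neighbourhood has small weight.* By (11) and (14), and then by (13) and Lemma 6,
$$\sum_{j\sim i}w_j\le2\operatorname{vol}\big(N(P_i)\cap A'\big)\le4v+2\big(b+O(\eta)\big)^n\le e^{O(\eta)n}b^n.\tag{18}$$

*Unrelated indices give a spherical code.* Suppose $i\not\sim j$. Lemma 3 and (17) give $K(P_i',P_j')=o(1)$. Therefore, by (16),
$$1-o(1)\le\iint|x-x'|^2\,dP_i'(x)\,dP_j'(x')=1-2\tau+2(\lambda^2-1)b^2-2u_i\cdot u_j+O(\eta).$$
Since $\tau\ge b^2-O(\eta)$, we get
$$u_i\cdot u_j\le(\lambda^2-2)b^2+O(\eta).$$
The condition $\lambda\sin(\theta/2)<1$ is equivalent to $\lambda^2-2<\lambda^2\cos\theta$. Also $b\ge1/5$, $\cos\theta\ge0$, and $|u_i|,|u_j|\ge\lambda b$. Hence, for small $\eta$,
$$u_i\cdot u_j\le\lambda^2b^2\cos\theta\le|u_i||u_j|\cos\theta .$$

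A maximal set of pairwise unrelated indices therefore has at most $S(n,\theta)$ elements. Every index in $\mathcal I$ is related to one of them. So (18) gives
$$W\le S(n,\theta)\,e^{O(\eta)n}b^n.$$
Together with (15), this gives $\alpha^n\le e^{O(\eta)n}S(n,\theta)(1+\lambda)^{-n}$.

Steps 3 and 4 prove (12), and hence Theorem A. ∎
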